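\documentclass[11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\diag}{\operatorname{diag}}

\title{On radical rings with finitely generated adjoint group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
An associative ring $A$ is radical if it is a group under the operation $a \circ b = a + b + ab$. A set that generates $A$ as a ring is usually far from generating this adjoint group, or the Lie ring of $A$. A long-standing problem asks whether a radical ring with finitely generated adjoint group must be nilpotent or, equivalently, Lie nilpotent.

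We show that the answer is negative. We construct a non-nilpotent nil ring $A$ and a finite set that generates $A$ simultaneously as an associative ring, as a Lie ring and as a group. The lower central series of the group and of the Lie ring both coincide with the series of powers of $A$. The ring can be chosen torsion-free or of any prime characteristic. In prime characteristic we also give a counterexample of finite Gelfand--Kirillov dimension.

Moreover, every countable nil ring, every countable residually nilpotent ring and every countable Lie nilpotent radical ring embeds in a radical ring whose adjoint group is generated by $52$ elements.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $A$ be an associative ring, not necessarily unital. Then $A$ is a Lie ring under $[a,b] = ab - ba$ and a monoid under $a \circ b = a + b + ab$. If this monoid is a group, then $A$ is called \textit{radical} and the group is its \textit{adjoint group} $A^{\circ}$. These are the rings that coincide with their Jacobson radical; every nil ring is among them. We identify $A^{\circ}$ with the multiplicative group $1 + A$.

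Let $X$ be a subset of a radical ring $A$. If $X$ generates the Lie ring of $A$, then it generates the associative ring $A$. If $X$ generates the group $A^{\circ}$, then $X$ and the inverses of its elements in $A^{\circ}$ generate the associative ring $A$. In the opposite direction much is lost. For example, the ring $x\Fp[x]/(x^{n+1})$ has one generator, while its Lie ring needs $n$ generators and its adjoint group needs $n - \lfloor n/p \rfloor$. Thus finite generation of the whole adjoint group looks like a severe restriction, and one is led to the following problem (see \cite{AK07, Greenfeld19, Sysak10}).

\medskip
\noindent
\textbf{Problem.} \textit{Is every radical ring with finitely generated adjoint group nilpotent? Is this true at least for nil rings?}

\medskip
We answer both questions in the negative.

\begin{theorem}
\label{main}
There is a nil ring that is not nilpotent and whose adjoint group is generated by $48$ elements. It can be chosen to have a free additive group, or to be an algebra over $\Fp$ for any given prime $p$.
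\end{theorem}

Let $L_1 = A$ and $L_{n+1} = [L_n, A]$, and let $T^{(n)}$ be the ideal of $A$ generated by $L_n$. The ring $A$ is \textit{Lie nilpotent} if $L_n = 0$ for some $n$. Jennings \cite{Jennings55} proved that a radical ring is Lie nilpotent precisely when its adjoint group is nilpotent, and Du \cite{Du92} showed that the two classes are equal. By a theorem of Watters \cite{Watters68}, a radical ring whose adjoint group is finitely generated and nilpotent is itself nilpotent. So the Problem also asks whether finite generation of $A^{\circ}$ forces Lie nilpotency.

The gap between the different kinds of generating sets is the subject of the paper of Dias and Krasilnikov \cite{DK17}. Nilpotency of a group or of a Lie algebra can be tested on generators, but Lie nilpotency of an associative algebra cannot, because its generators need not generate its Lie algebra. They showed that, when $3$ is invertible, it is enough to add the products of two generators. Under the same assumption this answered a question from Sysak's survey on adjoint groups \cite[Question 3.1]{Sysak10}.

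Golod \cite{Golod64} constructed finitely generated nil algebras that are not nilpotent, and found infinite finitely generated periodic groups as \textit{subgroups} of their adjoint groups. Bell and Madill \cite{BM15} constructed an infinite-dimensional graded algebra that is finitely generated as a Lie algebra and whose homogeneous elements of positive degree are nilpotent; however, that algebra is primitive. The closest result on the Problem known to us is due to Greenfeld \cite{Greenfeld19}. He proved that the adjoint group of a non-nilpotent radical ring is never boundedly generated, and he constructed an infinite-dimensional finitely generated nil algebra whose adjoint group is generated by a set, not claimed to be finite, of elements of bounded order.

In our example the gap between the three structures disappears completely. We write $\gamma_n(G)$ for the $n$th term of the lower central series of a group $G$.

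\begin{theorem}
\label{precise}
Let $R$ be a non-zero unital commutative ring and let $k \ge 1$. There are an associative $R$-algebra $A$ and a set $X \subset A$ of $16(k+2)$ elements, each of square zero, with the following properties:
\begin{itemize}
\item[i)] $A$ is a free $R$-module and is not nilpotent;
\item[ii)] any $k$ elements of $A$ generate a nilpotent subalgebra; in particular, $A$ is nil;
\item[iii)] $X$ generates $A$ both as an associative algebra and as a Lie algebra, and the elements $rx$ $(r \in R,\ x \in X)$ generate the group $A^{\circ}$;
\item[iv)] $\gamma_n(A^{\circ}) = L_n = T^{(n)} = A^n$ for all $n \ge 1$.
\end{itemize}
\end{theorem}

If $x^2 = 0$ then $1 + rx = (1+x)^r$ for $r \in \Z$. Hence Theorem \ref{main} is the case $k = 1$, $R = \Z$ or $R = \Fp$ of Theorem \ref{precise}.

The construction rests on the following combinatorial fact. A \textit{rotation} of a word $uv$ is a word $vu$, and $|w|$ is the length of $w$.

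\begin{proposition}[cf. \cite{BM15, BO20}]
\label{words}
There is a set $\LL$ of non-empty words over an alphabet $\Sigma$ of $16$ letters such that
\begin{itemize}
\item[i)] $\Sigma \subset \LL$, and each non-empty subword of a word of $\LL$ belongs to $\LL$;
\item[ii)] for each $m \ge 1$, the number of words of length $m$ in $\LL$ is positive and at most $2048\, m$;
\item[iii)] each word of length at least $2$ has a rotation that does not belong to $\LL$.
\end{itemize}
\end{proposition}

Sets of this kind were found by Bell and Madill \cite{BM15} and, over $5$ letters, by Badkobeh and Ochem \cite{BO20}. A short independent construction is given in the Preliminaries. We combine the monomial algebra of $\LL$ with a Golod--Shafarevich algebra by means of a Segre product. The second factor makes each element of $1 + A$ a \textit{finite} product of elements $1 + h$ with $h$ homogeneous. The first factor makes each of these a product of group commutators in the generators, with no error terms.

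The exponential growth of Golod--Shafarevich algebras is not the source of the phenomenon.

\begin{theorem}
\label{growth}
For each prime $p$ there is an infinite-dimensional nil $\Fp$-algebra of finite Gelfand--Kirillov dimension whose adjoint group is finitely generated and has Kazhdan's property $(T)$.
\end{theorem}

Finally, we show that finite generation of the adjoint group puts very little restriction on subrings. A ring is \textit{residually nil} if each of its non-zero elements has a non-zero image in some nil quotient.

\begin{theorem}
\label{embedding}
Let $B$ be a countable ring all of whose finitely generated subrings are residually nil. Then $B$ embeds in a radical ring $C$ whose adjoint group is generated by $52$ elements. If $B$ is an $\Fp$-algebra, then $C$ can be chosen to be an $\Fp$-algebra. If all matrix rings $M_n(B)$ are nil, then $C$ can in addition be chosen nil.
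\end{theorem}

\begin{corollary}
\label{classes}
Let $B$ be a countable ring that is nil, or residually nilpotent, or radical and Lie nilpotent. Then $B$ embeds in a radical ring with finitely generated adjoint group.
\end{corollary}

\noindent
\textbf{Remarks.}
1. Take $R = \Fp$ in Theorem \ref{precise}. Then $\Fp \oplus A$ is an infinite local ring whose whole group of units is finitely generated and periodic. In the language of braces \cite{Rump07}, $A$ is a two-sided brace whose multiplicative group is finitely generated and whose additive group is not.

2. By Corollary \ref{classes}, a radical ring with finitely generated adjoint group may contain a free ring, or a simple nil ring \cite{Smok02}. So it need be neither nil nor residually nilpotent. The augmentation ideal of the group algebra over $\Fp$ of a locally finite $p$-group is locally nilpotent. Hence, by Theorem \ref{embedding}, each countable locally finite $p$-group embeds in the finitely generated adjoint group of a nil $\Fp$-algebra.

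3. The proof of Theorem \ref{precise} uses Golod's generic relations \cite{Golod64}; compare also the use of nil algebras with prescribed generators of the adjoint group in \cite{Greenfeld19}. Lemma \ref{small} follows the method of Lenagan, Smoktunowicz and Young \cite{LS07, LSY12}. The last step in the proof of Theorem \ref{embedding} is a variant of the matrix wreath products of \cite{Beidar81, AAJZ19}, which were used there to embed radical and nil algebras in finitely generated ones.

4. We have not tried to minimize the numbers $48$ and $52$. We do not know whether Theorem \ref{embedding} holds for every countable radical ring.

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

For elements $g, h$ of a group we write $(g,h) = g^{-1} h^{-1} g h$. Direct multiplication shows that, in any associative ring,
\begin{equation}
\label{steinberg}
a^2 = b^2 = ba = 0 \qquad \Longrightarrow \qquad [a,b] = ab \quad \mbox{and} \quad (1+a, 1+b) = 1 + ab.
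\end{equation}
We also use the following factorization of a block matrix in which $u$ is invertible:
\begin{equation}
\label{LDU}
\begin{pmatrix} c & \xi \\ \eta & u \end{pmatrix}
=
\begin{pmatrix} 1 & \xi u^{-1} \\ 0 & 1 \end{pmatrix}
\begin{pmatrix} c - \xi u^{-1} \eta & 0 \\ 0 & u \end{pmatrix}
\begin{pmatrix} 1 & 0 \\ u^{-1} \eta & 1 \end{pmatrix} .
\end{equation}

The next lemma is standard.

\begin{lemma}
\label{gauss}
Let $E = \bigoplus_{\lambda, \mu} E_{\lambda \mu}$ be a ring such that $E_{\lambda \mu} E_{\mu \nu} \subseteq E_{\lambda \nu}$ and $E_{\lambda \mu} E_{\mu' \nu} = 0$ for $\mu \ne \mu'$. Suppose that all the rings $E_{\lambda \lambda}$ are radical. Then
\begin{itemize}
\item[i)] $E$ is radical, and each element of $1 + E$ is a product of elements of the groups $1 + E_{\lambda \mu}$;
\item[ii)] if $\lambda \ne \mu$, $\xi \in E_{\lambda \mu}$ and $\eta \in E_{\mu \lambda}$, then $(1 + \xi \eta)^{-1} (1 + \eta \xi)$ belongs to the group generated by $1 + E_{\lambda \mu}$ and $1 + E_{\mu \lambda}$.
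\end{itemize}
\end{lemma}

\begin{proof}
An element of $E$ involves finitely many indices. Induction on their number, using (\ref{LDU}), gives the factorization in i). All the factors are invertible in $1 + E$, so $E$ is radical. For ii), apply (\ref{LDU}) to
\[
(1 + \eta)(1 + \xi) = \begin{pmatrix} 1 & \xi \\ \eta & 1 + \eta \xi \end{pmatrix}
\]
and note that $1 - \xi (1 + \eta \xi)^{-1} \eta = (1 + \xi \eta)^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{words}]
Let $\Sigma = \Z/8\Z \times \{ 0, 1 \}$, and call the first coordinate of a letter its \textit{position}. Fix a bijection $\alpha \mapsto (\varepsilon_0, \varepsilon_1, \varepsilon_2, \varepsilon_3)$ from $\Sigma$ to $\{ 0,1 \}^4$. Define an endomorphism $\sigma$ of the free monoid on $\Sigma$ by
\[
\sigma(\alpha) = (0, \varepsilon_0)(1, \varepsilon_1)(2, \varepsilon_2)(3, \varepsilon_3)(4, \varepsilon_0)(5, \varepsilon_1)(6, \varepsilon_2)(7, \varepsilon_3).
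\]
Each half of $\sigma(\alpha)$ determines $\alpha$; in particular, $\sigma$ is injective. Let $\LL$ be the set of non-empty subwords of the words $\sigma^n(\alpha)$ $(n \ge 0,\ \alpha \in \Sigma)$. Then i) is clear, and $\LL$ has words of every length.

Let $n$ be the least integer such that $8^n \ge m$. A word of $\LL$ of length $m$ occurs in some $\sigma^n(\alpha \beta)$ $(\alpha, \beta \in \Sigma)$, starting at one of the first $8^n$ places. Hence there are at most $16^2 \cdot 8^n \le 2048\, m$ such words. This proves ii).

Each word of $\LL$ of length at least $2$ occurs in $\sigma(v)$ for some $v \in \LL$. Therefore the positions of its consecutive letters increase by $1$ modulo $8$. In particular, $\alpha \alpha \notin \LL$ for all $\alpha \in \Sigma$.

Suppose that iii) fails, and let $w$ be a shortest word with $|w| \ge 2$ all of whose rotations belong to $\LL$. Any two cyclically consecutive letters of $w$ are consecutive in some rotation. Hence the positions increase cyclically, and $8$ divides $|w|$. After a rotation we may assume that $w$ starts with position $0$.

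A word of $\LL$ that starts with position $0$ and has length divisible by $8$ consists of whole blocks of some $\sigma(v)$ $(v \in \LL)$, so it lies in $\sigma(\LL)$. Thus $w = \sigma(u)$ with $u \in \LL$. If $u'$ is a rotation of $u$, then $\sigma(u')$ is a rotation of $w$ of the same kind, so $u' \in \LL$ by the injectivity of $\sigma$. By the minimality of $w$, the word $u$ is a single letter $\alpha$.

Now consider the rotation of $w$ by $4$ places. It occurs in some $\sigma(v)$ $(v \in \LL)$ as the second half of a block $\sigma(\beta)$ followed by the first half of the next block $\sigma(\beta')$. Since each half determines the letter, $\beta = \beta' = \alpha$. So $\alpha \alpha \in \LL$, a contradiction.
\end{proof}

From now on $\Sigma$ and $\LL$ are fixed. Note that
\begin{equation}
\label{squarefree}
ww \notin \LL \qquad \mbox{for each non-empty word } w.
\end{equation}
Indeed, if $|w| \ge 2$ then all rotations of $w$ are subwords of $ww$, and if $|w| = 1$ then $ww$ is its own only rotation.

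Let $R$ be a unital commutative ring. Let $N = \bigoplus_{m \ge 1} N_m$ be a graded associative $R$-algebra generated by elements $y_1, \dots, y_d \in N_1$. Define
\[
A(N) = \bigoplus_{w \in \LL} A_w, \qquad A_w = w \otimes N_{|w|} \cong N_{|w|},
\]
with the multiplication
\[
(u \otimes a)(v \otimes b) =
\begin{cases}
uv \otimes ab & \mbox{if } uv \in \LL, \\
0 & \mbox{otherwise.}
\end{cases}
\]
It is associative by Proposition \ref{words} i). The elements of $A_w$ are called \textit{homogeneous of length} $|w|$. The set
\[
X = \{ \alpha \otimes y_i \mid \alpha \in \Sigma, \ 1 \le i \le d \}
\]
generates $A = A(N)$, and $A^n = \bigoplus_{|w| \ge n} A_w$. By (\ref{squarefree}) we have $A_w A_w = 0$, so $h \mapsto 1 + h$ is an isomorphism from the additive group $A_w$ to a multiplicative group.

\begin{lemma}
\label{homogeneous}
Let $G$ be the group generated by the elements $1 + rx$ $(r \in R,\ x \in X)$, and let $\mathfrak g$ be the Lie subalgebra of $A(N)$ generated by $X$. If $h \in A_w$ and $|w| = n$, then $1 + h \in \gamma_n(G)$, and $h$ belongs to the $n$th term of the lower central series of $\mathfrak g$.
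\end{lemma}

\begin{proof}
By the preceding observation we may assume that $h = r\, w \otimes y_{i_1} \dots y_{i_n}$ with $r \in R$. The case $n = 1$ is clear. Let $n > 1$. By Proposition \ref{words} iii), we can write $w = uv$ with $vu \notin \LL$; here $u$ and $v$ are non-empty because $w \in \LL$. Accordingly $h = ab$ with $a \in A_u$ and $b \in A_v$, and $a^2 = b^2 = ba = 0$. By (\ref{steinberg}), we have $h = [a,b]$ and $1 + h = (1+a, 1+b)$. The lemma follows by induction on $n$, since $(\gamma_i(G), \gamma_j(G)) \subseteq \gamma_{i+j}(G)$ and similarly for $\mathfrak g$.
\end{proof}

The matrix ring $M_s(A)$ has the similar decomposition $\bigoplus_w M_s(A_w)$.

\begin{lemma}
\label{finiteproduct}
Let $A = A(N)$ and $a \in M_s(A^n)$. Suppose that the homogeneous components of $a$ generate a nilpotent subring. Then $1 + a$ is a finite product of elements $1 + h$, where each $h$ is homogeneous of length at least $n$.
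\end{lemma}

\begin{proof}
Let $S$ be the subring generated by the components of $a$. It contains the components of all its elements, and their lengths are at least $n$ and are bounded above. Let $0 \ne b \in S$, let $j$ be the least length of a non-zero component of $b$, and let $b_1, \dots, b_t$ be the components of length $j$. Then
\[
1 + b = (1 + b_1) \cdots (1 + b_t)(1 + b'),
\]
where $b' \in S$ has only components of length greater than $j$. Starting from $b = a$, we reach $b' = 0$ after finitely many steps.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorem \ref{precise} and of Theorem \ref{growth}}

We use the Golod--Shafarevich theorem \cite{GS64, Golod64} in the following form. Let an associative algebra over a field be given by $d$ generators and by $r_m$ homogeneous relations of degree $m$ for each $m \ge 2$. If $1 - d \tau + \sum_m r_m \tau^m < 0$ for some $\tau > 0$, then the algebra is infinite-dimensional.

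\begin{lemma}
\label{golod}
Let $k \ge 1$ and $d = k + 2$. There is a graded ring $N = \bigoplus_{m \ge 1} N_m$, generated by a basis $y_1, \dots, y_d$ of $N_1$, in which all $N_m$ are non-zero free abelian groups and the following holds. For each $\ell \ge 1$ there is an integer $n$ such that, for each unital commutative ring $R$ and all elements
\[
b_{w,i} \in R \otimes N_{|w|} \qquad (w \in \LL, \ |w| \le \ell, \ 1 \le i \le k),
\]
we have $b_{w_1, i_1} \cdots b_{w_n, i_n} = 0$ whenever $w_1 \cdots w_n \in \LL$.
\end{lemma}

\begin{proof}
Choose $\tau$ with $\frac{1}{k+2} < \tau < \frac{1}{k+1}$. Then $\varepsilon = d \tau - 1 > 0$ and $\theta = k \tau / (1 - \tau) < 1$.

Fix $\ell$. For $w \in \LL$ with $|w| \le \ell$ and for $1 \le i \le k$, put
\[
g_{w,i} = \sum_{z} t_{w,i,z} \, z ,
\]
where $z$ runs over the monomials of degree $|w|$ in non-commuting variables $y_1, \dots, y_d$, and the $t_{w,i,z}$ are central indeterminates. Let $c$ be the number of these indeterminates; it depends only on $\ell$ and $k$.

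For $n \ge 2$, consider all products $g_{w_1, i_1} \cdots g_{w_n, i_n}$ such that $w_1 \cdots w_n \in \LL$. Such a product is homogeneous in the $y_j$, of degree $m = |w_1 \cdots w_n| \le \ell n$. It involves at most $(n+1)^c$ monomials in the indeterminates $t_{w,i,z}$. Let $\mathcal R(\ell, n) \subset \Z \langle y_1, \dots, y_d \rangle$ be the set of the coefficients of all these monomials in all these products.

A product of degree $m$ is determined by a word of $\LL$ of length $m$, by a cutting of this word into $n$ non-empty pieces, and by the indices $i_1, \dots, i_n$. Hence, by Proposition \ref{words} ii),
\[
\sum_{f \in \mathcal R(\ell, n)} \tau^{\deg f} \le 2048 \, \ell n \, (n+1)^c \, k^n \sum_{m \ge n} \binom{m-1}{n-1} \tau^m = 2048 \, \ell n \, (n+1)^c \, \theta^n .
\]
The right-hand side tends to $0$ as $n$ grows. Choose $n = n_{\ell} \ge 2$ so that it is less than $\varepsilon / 2^{\ell}$.

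By the Golod--Shafarevich theorem, the $\mathbb Q$-algebra with generators $y_1, \dots, y_d$ and relations $\bigcup_{\ell} \mathcal R(\ell, n_{\ell})$ is infinite-dimensional. Let $N$ be its non-unital subring generated by $y_1, \dots, y_d$. Each $N_m$ is non-zero, finitely generated and torsion-free, hence free. The products $g_{w_1, i_1} \cdots g_{w_n, i_n}$ considered above, with $n = n_{\ell}$, vanish over $N$. Any family $b_{w,i}$ is obtained from the $g_{w,i}$ by giving the $t_{w,i,z}$ values in $R$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Let $N$ be as in Lemma \ref{golod}, and let $A = A(R \otimes N)$. The set $X$ has $16 d = 16(k+2)$ elements, each of square zero. Every $A_w$ $(w \in \LL)$ is a non-zero free $R$-module, and $\LL$ has words of every length. This gives i).

Let $a_1, \dots, a_k \in A$. For some $\ell$ we can write $a_i = \sum_{|w| \le \ell} w \otimes b_{w,i}$. Let $n$ be as in Lemma \ref{golod}. A product of $n$ of the components $w \otimes b_{w,i}$ is zero by the definition of $A$ if $w_1 \cdots w_n \notin \LL$, and it is zero by the lemma if $w_1 \cdots w_n \in \LL$. Thus
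\begin{equation}
\label{components}
\mbox{the components of any $k$ elements of $A$ generate a nilpotent subalgebra.}
\end{equation}
In particular, ii) holds.

Let $G$ and $\mathfrak g$ be as in Lemma \ref{homogeneous}, and let $a \in A^n$. By (\ref{components}) and Lemma \ref{finiteproduct}, the element $1 + a$ is a product of elements $1 + h$ with $h$ homogeneous of length at least $n$. By Lemma \ref{homogeneous}, $1 + a \in \gamma_n(G)$. The same lemma shows that $a$ belongs to the $n$th term of the lower central series of $\mathfrak g$.

For $n = 1$ this gives $G = 1 + A$ and $\mathfrak g = A$, which is iii). For arbitrary $n$ it gives $1 + A^n \subseteq \gamma_n(1 + A)$ and $A^n \subseteq L_n$. On the other hand, $L_n \subseteq T^{(n)} \subseteq A^n$. Also $\gamma_n(1 + A) \subseteq 1 + A^n$, by induction and the identity
\[
(1 + a, 1 + b) = 1 + (1+a)^{-1} (1+b)^{-1} [a,b].
\]
This gives iv) and completes the proof of Theorem \ref{precise}.
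\end{proof}

Now we turn to Theorem \ref{growth}. Let $\FF = \Fp \langle y_1, y_2 \rangle = \bigoplus_n \FF_n$ be the free algebra, and let $t$ be a central indeterminate. By a \textit{system} we mean a family $(b_{\alpha})_{\alpha \in \Sigma}$ of square matrices of the same size with entries in $\Fp[t] \otimes \FF_1$. For a word $w = \alpha_1 \dots \alpha_n$ we put $b_w = b_{\alpha_1} \cdots b_{\alpha_n}$.

\begin{lemma}
\label{small}
There is a graded quotient $N$ of $\bigoplus_{n \ge 1} \FF_n$ such that $0 < \dim N_{\ell} \le 4 (2 \ell)^{51}$ for all $\ell \ge 1$ and, for each system, the matrix $b_w$ vanishes over $\Fp[t] \otimes N$ for all sufficiently long $w \in \LL$.
\end{lemma}

\begin{proof}
There are countably many systems; enumerate them. For the $i$th system, let $W_{i,n} \subseteq \FF_n$ be the span of the coefficients of the powers of $t$ in the entries of all matrices $b_w$ with $w \in \LL$, $|w| = n$. By Proposition \ref{words} ii), $\dim W_{i,n} \le c_i n^2$ for some constant $c_i$. So we can choose integers $m_i \ge 16$ such that $m_{i+1} \ge 2 m_i$ and the space $W_i = W_{i, 2^{m_i}}$ has dimension at most $2^{3 m_i}$. Let $j_i$ be the least integer with $2^{j_i} > 3 m_i$. Then $2^{j_i} \le 6 m_i$ and $j_i \le m_i / 2$.

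We define spaces $V_n$ and surjective linear maps $\pi_n : \FF_{2^n} \to V_n$. Let $V_0 = \FF_1$, and let $\pi_0$ be the identity. For $n \ge 1$, the space $V_n$ will be a quotient of $V_{n-1} \otimes V_{n-1}$, and $\pi_n$ will be induced by $\pi_{n-1} \otimes \pi_{n-1}$. If $m_i - j_i < n < m_i$ for some $i$, take $V_n = V_{n-1} \otimes V_{n-1}$. For all other $n$ take a $2$-dimensional quotient, and for $n = m_i$ choose it so that $\pi_{m_i}(W_i) = 0$. This is possible because
\[
\dim ( V_{m_i - 1} \otimes V_{m_i - 1} ) = 2^{2^{j_i}} \ge 2^{3 m_i} + 2.
\]
The range $m_i - j_i < h < m_i$ meets $[0,n]$ only if $m_i < 2n$. Therefore
\begin{equation}
\label{dimV}
\sum_{h=0}^n \log_2 \dim V_h \le n + 1 + \sum_{m_i < 2n} 2^{j_i} \le n + 1 + 6 \sum_{m_i < 2n} m_i \le 25 n + 1 .
\end{equation}

Let $I_{\ell}$ consist of all $f \in \FF_{\ell}$ such that $\pi_n(z f z') = 0$ for all $n$ and all monomials $z, z'$ with $\deg (z f z') = 2^n$. Then $I = \bigoplus_{\ell \ge 1} I_{\ell}$ is an ideal; let $N = \bigoplus_{\ell \ge 1} \FF_{\ell} / I_{\ell}$. Since $I_{2^n} \subseteq \ker \pi_n$, we have $N_{2^n} \ne 0$ for all $n$, and so $N_{\ell} \ne 0$ for all $\ell$.

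Number the places in a monomial starting from $0$, and call an interval of the form $[j 2^h, (j+1) 2^h)$ \textit{dyadic}. For each partition of $[0, 2^n)$ into dyadic intervals, $\pi_n$ factors through the tensor product of the corresponding maps $\pi_h$.

Consider the $i$th system and a word $w \in \LL$ with $|w| \ge 2^{m_i + 1}$. Any interval of length $|w|$ contains a dyadic interval of length $2^{m_i}$. Write accordingly $w = w' w'' w'''$ with $|w''| = 2^{m_i}$. Then $b_w = b_{w'} b_{w''} b_{w'''}$ and $w'' \in \LL$, so $\pi_{m_i}$ kills the coefficients of the entries of $b_{w''}$. Hence the coefficients of the entries of $b_w$ belong to $I$.

It remains to bound $\dim N_{\ell}$. Let $n$ be the least integer with $2^n \ge \ell$. An interval of length $\ell$ is the disjoint union of its maximal dyadic subintervals. Their lengths are at most $2^n$, and each length occurs at most twice. The corresponding tensor product of the maps $\pi_h$ is a linear map on $\FF_{\ell}$, of rank at most $2^{50 n + 2}$ by (\ref{dimV}). This map depends only on the left end of the interval modulo $2^n$. An element of $\FF_{\ell}$ killed by all these $2^n$ maps belongs to $I$. Thus $\dim N_{\ell} \le 2^{51 n + 2} \le 4 (2 \ell)^{51}$.
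\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Let $N$ be as in Lemma \ref{small}, let $A = A(N)$ and let $S = \Fp \oplus A$ be its unital hull. We show that $M_3(A)$ has the required properties. It is infinite-dimensional, and its growth is polynomial by Lemma \ref{small} and Proposition \ref{words} ii).

Call a square matrix $f$ \textit{linear} if $f = \sum_{\alpha \in \Sigma} \alpha \otimes b_{\alpha}$ for some system $(b_{\alpha})$. By Lemma \ref{small}, the components $\alpha \otimes b_{\alpha}$ of a linear matrix generate a nilpotent ring. In particular, $1 + f$ is invertible over $S[t]$.

We use Higman's linearization \cite{Higman40}. Let $a$ be a square matrix over $A[t]$, and suppose that its $(i,j)$ entry contains a term $uv$, where $u$ and $v$ are homogeneous. Remove this term, and add to $1 + a$ a new row and a new column, with $u$ in row $i$, with $-v$ in column $j$, with $1$ on the diagonal and with zeros elsewhere. By (\ref{LDU}), the new matrix differs from $\diag(1+a, 1)$ by products of elementary matrices. After finitely many such steps we obtain a matrix $1 + f$ with $f$ linear. If $a$ does not involve $t$, then neither does $f$.

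It follows that $1 + a$ is invertible over $S[t]$. In particular, for $a \in M_s(A)$ the matrix $1 - ta$ has a polynomial inverse, so $a$ is nilpotent. Thus all the rings $M_s(A)$ are nil, and $S$ is a local ring.

It also follows that $K_1(S)$ is generated by the image of $\Fp^{\times}$ and by the classes of the matrices $1 + f$, where $f$ is linear and does not involve $t$. By Lemma \ref{finiteproduct}, such a matrix is a product of matrices $1 + h$ with $h \in M_s(A_w)$. Since $A_w A_w = 0$, each of these is a product of elementary matrices and of diagonal matrices with diagonal entries in $1 + A_w$. By Lemma \ref{homogeneous}, the abelian group $K_1(S)$ is therefore generated by the image of $\Fp^{\times}$ and by the classes of $1 + x$ $(x \in X)$. These are finitely many elements of finite order, so $K_1(S)$ is finite.

For a local ring $S$, the subgroup $E_3(S)$ generated by the elementary matrices is normal in $GL_3(S)$, and $GL_3(S)/E_3(S) \cong K_1(S)$ \cite{Bass68, Vaserstein69}. Hence $E_3(S)$ has finite index in $GL_3(S)$. So does $1 + M_3(A)$, the kernel of the map $GL_3(S) \to GL_3(\Fp)$. The group $E_3(S)$ is generated by the elementary matrices whose off-diagonal entry lies in $X \cup \{ 1 \}$. It has property $(T)$ by the theorem of Ershov and Jaikin-Zapirain \cite{EJ10}, which asserts this for every finitely generated unital ring $S$. Both properties pass to commensurable groups, so they hold for $1 + M_3(A)$.
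\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{embedding}}

In this section $R = \Fp$ if $B$ is an $\Fp$-algebra, and $R = \Z$ otherwise. All rings are $R$-algebras.

By a \textit{pair} $(E, \hat E)$ we mean a unital ring $\hat E$ together with an ideal $E$ that is a radical ring. An element of $1 + E$ is \textit{special} if it has the form
\[
(1 + xy)(1 + yx)^{-1} \qquad (x \in \hat E, \ y \in E).
\]
Such elements are familiar from algebraic $K$-theory \cite{Vaserstein69}. The pair is \textit{good} if each element of $1 + E$ is a product of two special elements.

\begin{lemma}
\label{nilgood}
Each countable nil ring $B$ embeds in $E$ for some countable good pair $(E, \hat E)$. If all the rings $M_n(B)$ are nil, then so are all the rings $M_n(E)$.
\end{lemma}

\begin{proof}
Let $B^1 = R \oplus B$ be the unital hull of $B$. Let $(I_{\lambda})_{\lambda \in \Lambda}$ be a countable family in which each principal right ideal of $B^1$, including $0$ and $B^1$, occurs infinitely often. For $c \in B^1$ with $c I_{\mu} \subseteq I_{\lambda}$, let $c e_{\lambda \mu}$ be the endomorphism of $\bigoplus_{\nu} I_{\nu}$ that maps $I_{\mu}$ to $I_{\lambda}$ by left multiplication by $c$ and is zero on the other summands.

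Let $\hat E$ be the ring spanned by the identity and all the $c e_{\lambda \mu}$. Let $E_{\lambda \mu}$ be the set of those $c e_{\lambda \mu}$ for which $c \in B$. Then $E = \bigoplus E_{\lambda \mu}$ is an ideal of $\hat E$. Each $E_{\lambda \lambda}$ is a quotient of a subring of $B$, hence nil, so $E$ is radical by Lemma \ref{gauss}. If $I_{\lambda} = B^1$ then $E_{\lambda \lambda} \cong B$. Any finitely many elements of $E$ lie in a quotient of a subring of some $M_s(B)$; this gives the last assertion of the lemma.

We first check that each element of $1 + E$ is a product of special elements. By Lemma \ref{gauss} i), it suffices to consider $1 + c e_{\lambda \mu}$ with $c \in B$. If $\lambda \ne \mu$, this element is special: take $x = e_{\lambda \lambda}$ and $y = c e_{\lambda \mu}$. For the element $1 + c e_{\lambda \lambda}$, choose $\mu$ with $I_{\mu} = c I_{\lambda} \subseteq I_{\lambda}$, and take $x = e_{\lambda \mu}$, $y = c e_{\mu \lambda}$. Then $xy = c e_{\lambda \lambda}$ and $yx = c e_{\mu \mu}$. So $1 + c e_{\lambda \lambda}$ is the product of a special element and $1 + c e_{\mu \mu}$. Repeating this step, we pass through the ideals $c^j I_{\lambda}$. Since $c$ is nilpotent, we reach the zero ideal, and the remaining factor is $1$.

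Now we reduce the number of factors to two by a standard displacement argument (cf. \cite{BIP08}). Let $u = v_1 \cdots v_m$, where $v_i = (1 + x_i y_i)(1 + y_i x_i)^{-1}$ are the special elements just obtained. All the $x_i$ and $y_i$ are supported on a finite set $\Lambda_0 \subset \Lambda$. Choose $m$ disjoint copies of $\Lambda_0$ in $\Lambda$, carrying the same ideals, the last copy being $\Lambda_0$ itself. Write endomorphisms in the corresponding block form, so that $u = \diag(1, \dots, 1, u)$.

The element $v = \diag(v_1, \dots, v_m)$ is special. Put $h_1 = 1$, $h_i = (v_1 \cdots v_{i-1})^{-1}$ and $h = \diag(h_1, \dots, h_m)$. Let $g \in \hat E$ be the cyclic permutation of the copies for which $g h g^{-1} = \diag(h_2, \dots, h_m, h_1)$. Then
\[
g h g^{-1} h^{-1} = \diag(v_1^{-1}, \dots, v_{m-1}^{-1}, v_1 \cdots v_{m-1}),
\]
so $u = (g h g^{-1} h^{-1}) \, v$. The first factor is special, with $x = g$ and $y = (h - 1) g^{-1}$.
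\end{proof}

\begin{lemma}
\label{good}
Each ring $B$ as in Theorem \ref{embedding} embeds in $E$ for some countable good pair $(E, \hat E)$.
\end{lemma}

\begin{proof}
We may assume that $B \ne 0$. Let $b_1, b_2, \dots$ list the non-zero elements of $B$, with repetitions allowed, and let $B_n$ be the subring generated by $b_1, \dots, b_n$. A direct product of finitely many nil rings is nil. Hence $B_n$ has a nil quotient in which $b_1, \dots, b_n$ remain non-zero. By Lemma \ref{nilgood}, there are a good pair $(E_n, \hat E_n)$ and a homomorphism $\varphi_n : B_n \to E_n$ that kills none of $b_1, \dots, b_n$.

Let $\hat E' = \prod_n \hat E_n / \bigoplus_n \hat E_n$, and let $E'$ be the image of $\prod_n E_n$ in $\hat E'$. The pair $(E', \hat E')$ is good, because the number of special factors is the same in all coordinates. The map $b \mapsto (\varphi_n(b))_n$, whose coordinates are defined for all large $n$, embeds $B$ in $E'$.

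For each $e \in E'$, fix four elements that exhibit $1 + e$ as a product of two special elements. Let $\hat E$ be the smallest unital subring of $\hat E'$ that contains $B$ and, together with each $e \in E'$ lying in it, contains $(1+e)^{-1}$ and these four elements. Then $\hat E$ is countable, and the pair $(E' \cap \hat E, \hat E)$ is good.
\end{proof}

\begin{lemma}
\label{offdiagonal}
Let $(E, \hat E)$ be a good pair. Then the ring
\[
D = \begin{pmatrix} D_{11} & D_{12} \\ D_{21} & D_{22} \end{pmatrix} = \begin{pmatrix} E & \hat E \\ E & E \end{pmatrix}
\]
is radical, and the group $1 + D$ is generated by $1 + D_{12}$ and $1 + D_{21}$.
\end{lemma}

\begin{proof}
The ring $D$ is radical by Lemma \ref{gauss} i). Let $H$ be the group generated by $1 + D_{12}$ and $1 + D_{21}$. By Lemma \ref{gauss} ii), $H$ contains $\diag(1 + xy, (1 + yx)^{-1})$ for all $x \in \hat E$ and $y \in E$. Taking $x = 1$, we see that $H$ contains $\diag(u, u^{-1})$ for all $u \in 1 + E$. Hence it contains
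\[
\diag \bigl( 1 + xy, (1 + yx)^{-1} \bigr) \, \diag \bigl( (1 + yx)^{-1}, 1 + yx \bigr) = \diag \bigl( (1 + xy)(1 + yx)^{-1}, 1 \bigr) .
\]
Since the pair is good, $H$ contains $\diag(u, 1)$ for all $u \in 1 + E$, and then also $\diag(1, u)$. By Lemma \ref{gauss} i), $H = 1 + D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding}]
Let $(E, \hat E)$ be a countable good pair with $B \subseteq E$. We take it from Lemma \ref{nilgood} if all the rings $M_n(B)$ are nil, and from Lemma \ref{good} otherwise. Let $D$ be as in Lemma \ref{offdiagonal}. It is countable and contains a copy of $B$. Adjoin to $D$ the two diagonal idempotents, obtaining a unital ring $\hat D = R e_1 \oplus R e_2 \oplus D$ with $D_{ij} = e_i D e_j$.

Let $A$ and $X$ be as in Theorem \ref{precise} with $k = 1$, so that $|X| = 48$. Let $a_1, a_2, \dots$ be a basis of the unital hull $A^1 = R \oplus A$ over $R$; it is infinite. Put $P = A^1 \otimes_R \hat D$. This is a left $A^1$-module and a free right $\hat D$-module with the basis $a_n \otimes 1$. Define homomorphisms of right $\hat D$-modules $\eta_1, \eta_2 : P \to \hat D$ so that
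\[
\{ \eta_1(a_n \otimes 1) \mid n \ge 1 \} = D_{12}, \qquad \{ \eta_2(a_n \otimes 1) \mid n \ge 1 \} = D_{21}.
\]
Then $\eta_i = e_i \eta_i$. Let $Q$ be the span of the maps $d \, \eta_i \, a$ $(d \in \hat D,\ a \in A^1,\ i = 1,2)$. All maps in $Q$ take values in $D$.

Identify $\xi \in P$ with the map $\hat D \to P$, $d \mapsto \xi d$, and let $D$ act on $\hat D$ by left multiplication. Let $PQ$ be the span of the compositions $\xi \eta$ $(\xi \in P,\ \eta \in Q)$. Then
\[
C = \begin{pmatrix} A + PQ & P \\ Q & D \end{pmatrix}
\]
is a ring of endomorphisms of the free right $\hat D$-module $P \oplus \hat D$, and it contains $B$.

First we check that $C$ is radical. For $\xi \in P$ and $\eta \in Q$ we have $\eta \xi \in D$, so $1 + \xi \eta$ has the inverse $1 - \xi (1 + \eta \xi)^{-1} \eta \in 1 + PQ$. Consider an element $1 + a + \xi^{(1)} \eta^{(1)} + \dots + \xi^{(s)} \eta^{(s)}$ of $1 + A + PQ$. Multiplying it on the left by $(1 + a)^{-1}$ removes the term $a$ and changes only the $\xi^{(j)}$. Multiplying the result on the left by the inverse of its new first factor $1 + \xi^{(1)} \eta^{(1)}$ removes one more term, and so on. Thus each element of $1 + A + PQ$ is a product of an element of $1 + A$ and of elements $1 + \xi \eta$. In particular, $A + PQ$ is radical. By Lemma \ref{gauss} i), the ring $C$ is radical, and $1 + C$ is generated by
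\begin{equation}
\label{pieces}
1 + A, \quad 1 + D, \quad 1 + P, \quad 1 + Q \quad \mbox{and the elements } 1 + \xi \eta \ \ (\xi \in P,\ \eta \in Q).
\end{equation}

Put $\xi_i = 1 \otimes e_i \in P$. Let $H$ be the subgroup of $1 + C$ generated by the $52$ elements
\[
1 + x \ \ (x \in X), \qquad 1 + \xi_1, \quad 1 + \xi_2, \quad 1 + \eta_1, \quad 1 + \eta_2 .
\]
We show that $H$ contains all the elements (\ref{pieces}). By Theorem \ref{precise}, $1 + A \subseteq H$. The sets
\[
P_0 = \{ \xi \in P \mid 1 + \xi \in H \}, \qquad Q_0 = \{ \eta \in Q \mid 1 + \eta \in H \}
\]
are additive groups. Conjugation by $1 + A$ shows that $A^1 P_0 \subseteq P_0$ and $Q_0 A^1 \subseteq Q_0$.

In particular, $\xi = a_n \otimes e_2$ belongs to $P_0$. In the ring $C$ we have $\eta_1^2 = \xi^2 = 0$, and $\xi \eta_1 = 0$ because $e_2 e_1 = 0$. Also $\eta_1 \xi = \eta_1(a_n \otimes 1)$. By (\ref{steinberg}), $1 + \eta_1(a_n \otimes 1) \in H$ for all $n$; that is, $1 + D_{12} \subseteq H$. Similarly, $1 + D_{21} \subseteq H$. By Lemma \ref{offdiagonal}, $1 + D \subseteq H$.

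Conjugation by $1 + D$ now shows that $P_0 D \subseteq P_0$ and $D Q_0 \subseteq Q_0$. Since $\xi_i \hat D = R \xi_i + \xi_i D$ and $\hat D \eta_i = R \eta_i + D \eta_i$, we get $P_0 = P$ and $Q_0 = Q$. Finally, $(1 + \xi \eta)^{-1} (1 + \eta \xi) \in H$ for all $\xi \in P$ and $\eta \in Q$, by Lemma \ref{gauss} ii). Since $1 + \eta \xi \in 1 + D$, we obtain $1 + \xi \eta \in H$. Hence $H = 1 + C$.

Suppose now that all the rings $M_n(B)$ are nil. Then so are the rings $M_n(E)$, and so are the rings $M_n(D)$, because $D^2 \subseteq M_2(E)$. Let $J$ be the ideal of $C$ obtained by omitting the summand $A$. The ring $C/J$ is a quotient of $A$, so each element of $C$ has a power in $J^2$. An element of $J^2$ is given, in a basis of $P \oplus \hat D$, by a matrix with entries in $D$ that has only finitely many non-zero rows. The square submatrix formed by these rows and the corresponding columns is nilpotent, and therefore the whole matrix is nilpotent. Thus $C$ is nil. This completes the proof of Theorem \ref{embedding}.
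\end{proof}

\begin{proof}[Proof of Corollary \ref{classes}]
Nil rings and residually nilpotent rings satisfy the hypothesis of Theorem \ref{embedding}. Let $B$ be radical and Lie nilpotent, and let $S$ be a subring generated by a finite set. It suffices to check that $\bigcap_n S^n = 0$.

This finite set generates a nilpotent Lie ring $\mathfrak s$, whose additive group is finitely generated. Filter the unital hull $S^1 = \Z \oplus S$ by the powers of $\Z + \mathfrak s$. The associated graded ring is commutative and finitely generated, so $S^1$ is Noetherian. Since $S^1$ is Lie nilpotent, each non-zero ideal of each of its quotients contains a non-zero central element. Hence the ideal $S$ is generated by a finite sequence of elements, each central modulo the preceding ones.

In a Noetherian ring such an ideal has the Artin--Rees property \cite[\S 4.2]{MR01}: for each right ideal $I$ there is an $n$ with $I \cap S^n \subseteq I S$. Let $x \in \bigcap_n S^n$, and take $I = x S^1$. We obtain $x = xs$ for some $s \in S$. Since $1 - s$ is invertible in $1 + B$, it follows that $x = 0$.
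\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{AAJZ19}
A. Alahmadi, H. Alsulami, S.K. Jain, E. Zelmanov, \textit{Matrix wreath products of algebras: embedding theorems}, Transactions of the American Mathematical Society \textbf{372} (2019), 2389--2406.

\bibitem{AK07}
B. Amberg, L. Kazarin, \textit{Nilpotent $p$-algebras and factorized $p$-groups}, In: Groups St Andrews 2005, Vol. 1, London Mathematical Society Lecture Note Series \textbf{339}, Cambridge University Press, 2007, 130--147.

\bibitem{BO20}
G. Badkobeh, P. Ochem, \textit{Avoiding conjugacy classes on the $5$-letter alphabet}, RAIRO Theoretical Informatics and Applications \textbf{54} (2020), Article 2.

\bibitem{Bass68}
H. Bass, Algebraic $K$-theory, New York: Benjamin, 1968.

\bibitem{Beidar81}
K.I. Beidar, \textit{Radicals of finitely generated algebras}, Russian Mathematical Surveys \textbf{36} (1981), no. 6, 171--172.

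\bibitem{BM15}
J.P. Bell, B.W. Madill, \textit{Iterative algebras}, Algebras and Representation Theory \textbf{18} (2015), 1533--1546.

\bibitem{BIP08}
D. Burago, S. Ivanov, L. Polterovich, \textit{Conjugation-invariant norms on groups of geometric origin}, In: Groups of diffeomorphisms, Advanced Studies in Pure Mathematics \textbf{52} (2008), 221--250.

\bibitem{DK17}
C.W.G. Dias Jr, A. Krasilnikov, \textit{On Lie nilpotent associative algebras}, arXiv preprint, 2017.

\bibitem{Du92}
X. Du, \textit{The centers of a radical ring}, Canadian Mathematical Bulletin \textbf{35} (1992), 174--179.

\bibitem{EJ10}
M. Ershov, A. Jaikin-Zapirain, \textit{Property $(T)$ for noncommutative universal lattices}, Inventiones Mathematicae \textbf{179} (2010), 303--347.

\bibitem{Golod64}
E.S. Golod, \textit{On nil-algebras and finitely approximable $p$-groups}, Izvestiya Akademii Nauk SSSR, Seriya Matematicheskaya \textbf{28} (1964), 273--276. (in Russian)

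\bibitem{GS64}
E.S. Golod, I.R. Shafarevich, \textit{On the class field tower}, Izvestiya Akademii Nauk SSSR, Seriya Matematicheskaya \textbf{28} (1964), 261--272. (in Russian)

\bibitem{Greenfeld19}
B. Greenfeld, \textit{Generating adjoint groups}, Proceedings of the Edinburgh Mathematical Society \textbf{62} (2019), 733--738.

\bibitem{Higman40}
G. Higman, \textit{The units of group-rings}, Proceedings of the London Mathematical Society (2) \textbf{46} (1940), 231--248.

\bibitem{Jennings55}
S.A. Jennings, \textit{Radical rings with nilpotent associated groups}, Transactions of the Royal Society of Canada, Section III \textbf{49} (1955), 31--38.

\bibitem{LS07}
T.H. Lenagan, A. Smoktunowicz, \textit{An infinite dimensional affine nil algebra with finite Gelfand--Kirillov dimension}, Journal of the American Mathematical Society \textbf{20} (2007), 989--1001.

\bibitem{LSY12}
T.H. Lenagan, A. Smoktunowicz, A.A. Young, \textit{Nil algebras with restricted growth}, Proceedings of the Edinburgh Mathematical Society \textbf{55} (2012), 461--475.

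\bibitem{MR01}
J.C. McConnell, J.C. Robson, Noncommutative Noetherian rings, Graduate Studies in Mathematics \textbf{30}, Providence: American Mathematical Society, 2001.

\bibitem{Rump07}
W. Rump, \textit{Braces, radical rings, and the quantum Yang--Baxter equation}, Journal of Algebra \textbf{307} (2007), 153--170.

\bibitem{Smok02}
A. Smoktunowicz, \textit{A simple nil ring exists}, Communications in Algebra \textbf{30} (2002), 27--59.

\bibitem{Sysak10}
Ya.P. Sysak, \textit{The adjoint group of radical rings and related questions}, In: Ischia group theory 2010, World Scientific, 2012, 344--365.

\bibitem{Vaserstein69}
L.N. Vaserstein, \textit{On the stabilization of the general linear group over a ring}, Mathematics of the USSR-Sbornik \textbf{8} (1969), 383--400.

\bibitem{Watters68}
J.F. Watters, \textit{On the adjoint group of a radical ring}, Journal of the London Mathematical Society \textbf{43} (1968), 725--729.

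\end{thebibliography}

\end{document}
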